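\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\cA}{{\cal A}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cW}{{\cal W}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\on}{\operatorname}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Ker}{\on{Ker}}
\newcommand{\Mat}{\on{Mat}}
\newcommand{\GL}{\on{GL}}
\newcommand{\Sp}{\on{Sp}}
\newcommand{\gon}{\on{gon}}
\newcommand{\diag}{\on{diag}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\s}[1]{\langle #1 \rangle}

\newtheorem{Lm}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\begin{document}

\title{Gonality and the $p$-divisible group of a curve}
\author{Claude}
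\date{Autonomous unpublished manuscript}
\maketitle

The $p$-divisible group of a Jacobian in characteristic $p$ can force the gonality of the curve to be large, no matter how many ordinary factors it contains. To explain this, let $Y$ be a curve over a perfect field of characteristic $p>0$. The Dieudonn\'e module of its Jacobian is the sum of an ordinary module and of its local-local part $M(Y)$, on which $F$ and $V$ are topologically nilpotent. Which modules $M(Y)$ occur when $Y$ is hyperelliptic of arbitrarily large genus $g$? Prescribing $M(Y)$ is a condition of fixed codimension in the moduli space $\cA_g$ of principally polarized abelian varieties, and the hyperelliptic locus has dimension $2g-1$. So a count of dimensions predicts that every principally quasi-polarized local-local module occurs.

We show that this prediction fails in every characteristic, for hyperelliptic curves and for curves of any bounded gonality. We construct families of supersingular modules of rank $2n$, with $n$ arbitrarily large, whose general member can be $M(Y)$ only if $Y$ has gonality at least $n/(48p^{10})$ (Theorem~\ref{Th_1}). Modules that are excluded for a given gonality exist over every finite field (Theorem~\ref{Th_2}). These obstructions are read from the $p^2$-torsion of the Jacobian. In characteristic $3$ we also find one in the $p$-torsion: there is an Ekedahl--Oort stratum of codimension at most $231$ which misses the hyperelliptic locus in every genus $g\ge 21$ (Theorem~\ref{Th_3}).

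Cais, Ellenberg and Zureick-Brown \cite{CEZ} defined a uniform distribution on principally quasi-polarized $p$-divisible groups over $\FF_q$, and asked whether the Jacobian of a random hyperelliptic curve of large genus follows it. The answer is negative for $p=2$ by the work of Elkin and Pries \cite{EP}, and for $p=3$ by the computation of the distribution of $a$-numbers by Garton, Thunder and Weir \cite{GTW}. For $p\ge 5$ there was, to our knowledge, only numerical evidence. Theorem~\ref{Th_2} gives a negative answer for every $q$, and for every family of curves of bounded gonality.

In odd characteristic the earlier non-existence results for hyperelliptic curves, such as those of Ekedahl \cite{Ek}, Re \cite{Re} and Elkin \cite{El}, bound the size of $M(Y)$ in terms of $g$. They say nothing about a fixed module once $g$ is large. In the other direction, Glass and Pries \cite{GP} showed that the $p$-rank strata of the hyperelliptic locus are non-empty of the expected dimension. Pries and Ulmer \cite{PU} showed that for $p>3$ every $BT_1$ group scheme is a direct factor of the $p$-torsion of a hyperelliptic Jacobian, with a complement that need not be ordinary. See \cite{P1,P2} for surveys. We do not obtain any restriction on Newton polygons, nor on Ekedahl--Oort types for $p\ge 5$, and we do not compute the proportion of ordinary curves.

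The proof multiplies classes in Serre's Witt vector cohomology \cite{Se} by the Teichm\"uller lift of a function of small degree. This operation is defined on a submodule of bounded colength, whatever the genus. As a result a certain invariant of $M(Y)$ depends on a number of parameters that is linear in the $a$-number, while for arbitrary modules this number is quadratic. Multiplication of exact differentials by $p$-th powers is already used in \cite{Re}. Our count of parameters is a semilinear version of the familiar one for matrices of small displacement rank \cite{KKM}.

\medskip

{\scshape Notation.} The field $k$ is perfect of characteristic $p>0$, $W=W(k)$, and $\sigma$ is the Frobenius of $k$ or $W$, applied entrywise to vectors and matrices. Write $D=W[F,V]$ for the Dieudonn\'e ring and $\gm$ for the ideal generated by $F$ and $V$. The monomials $F^iV^{j-i}$, $0\le i\le j$, form a $k$-basis of $\gm^j/\gm^{j+1}$. For a $D$-module $Q$, the submodule killed by $\gm^j$ is $Q[\gm^j]$. A Dieudonn\'e module is a $D$-module $N$ that is free of finite rank over $W$. Its dual is $N^\vee=\Hom_W(N,W)$, with $(F\varphi)(z)=\sigma\varphi(Vz)$ and $(V\varphi)(z)=\sigma^{-1}\varphi(Fz)$.

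Unless stated otherwise, curves are smooth, projective and geometrically connected. For a curve $Y$, the module $M(Y)$ is the local-local part of $H^1_{\rm cris}(Y/W)$. The $a$-number $a(Y)$ is the dimension of $\Ker F\cap\Ker V$ in $M(Y)/p$. The gonality $\gon(Y)$ is the least degree of a non-constant function in $k(Y)$. We make no attempt to optimize constants.

\section{Socle pairs}

For a $k$-vector space $K$ we always give $K^4$ the twisted vector space structure
\begin{equation}\label{twist}
c\cdot(s_0,s_1,s_2,s_3)=(\sigma^3(c)s_0,\ \sigma(c)s_1,\ \sigma^{-1}(c)s_2,\ \sigma^{-3}(c)s_3).
\end{equation}

\begin{Def}
A \emph{pair} $(K,\Gamma)$ is a finite-dimensional $k$-vector space $K$ together with a subspace $\Gamma\subset K^4$. A morphism $(K,\Gamma)\to(K',\Gamma')$ is a linear map $K\to K'$ which, applied to each coordinate, sends $\Gamma$ into $\Gamma'$.
\end{Def}

\begin{Rem}\label{KS}
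An endomorphism of a pair acts linearly on $\Gamma$, so its Fitting decomposition on $K$ is a decomposition of the pair. Hence indecomposable pairs have local endomorphism rings, and the Krull--Schmidt theorem holds. In particular $(K,\Gamma)$ has at most $2^{\dim K}$ direct summands up to isomorphism.
\end{Rem}

\begin{Def}
Let $M$ be a Dieudonn\'e module and $Q=M[1/p]/M$. The \emph{socle pair} $\cP(M)=(K,\Gamma)$ is given by
$$
K=Q[\gm],\qquad
\Gamma=\{(F^3w,\ F^2Vw,\ FV^2w,\ V^3w)\mid w\in Q[\gm^4]\}.
$$
\end{Def}

The map $Q[\gm^4]\to K^4$ used here is $W$-linear for (\ref{twist}). The functor $\cP$ commutes with direct sums. Since $p^2\in\gm^4$, the pair $\cP(M)$ depends only on the $D$-module $M/p^2$. Since $p\in\gm$, the space $K$ is isomorphic to $\Ker F\cap \Ker V\subset M/p$.

\subsection{Socle pairs of some supersingular modules}

Let $r\ge1$ and $A=(A_1,A_2)\in\Mat_r(k)^2$. Let $\tilde A_i$ be the entrywise Teichm\"uller lift of $A_i$. Define $N_A$ as the $D$-module generated by a column $e$ of $r$ elements, with the relations
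\begin{equation}\label{relation}
V^3e=\tilde A_1FV^2e+\tilde A_2F^2Ve+F^3e.
\end{equation}
Put
$$
M_A=N_A^\vee,\qquad G_A=M_A\oplus N_A.
$$
Define also the pair $\cP_A=(k^r,\Gamma_A)$, where $\Gamma_A$ is given by the equation
\begin{equation}\label{GammaA}
\sigma^{-3}(s_0)=A_1\sigma^{-1}(s_1)+A_2\sigma(s_2)+\sigma^3(s_3).
\end{equation}

\begin{Lm}\label{Lm_MA}
{\rm (i)} $G_A$ is a supersingular Dieudonn\'e module of rank $12r$ and $a$-number $2r$, and it has a principal quasi-polarization.

{\rm (ii)} $\cP(M_A)\simeq\cP_A$.

{\rm (iii)} The morphisms $\cP_A\to\cP_{A'}$ are the matrices $T\in\Mat_r(k)$ such that
$$
\sigma^6(T)=T,\qquad \sigma^3(T)A_1=A'_1\sigma^{-1}(T),\qquad \sigma^3(T)A_2=A'_2\sigma(T).
$$
\end{Lm}

\begin{proof}
(i) The relation (\ref{relation}) and its image under $F$ read
$$
V^3e=p\tilde A_1Ve+p\tilde A_2Fe+F^3e,\qquad
F^4e=pV^2e-p^2\sigma(\tilde A_1)e-p\,\sigma(\tilde A_2)F^2e.
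$$
So the entries of $V^2e,Ve,e,Fe,F^2e,F^3e$ span $N_A$ over $W$. These formulas define operators with $FV=VF=p$ on the free $W$-module with this basis, so $N_A$ is free of rank $6r$. In $N_A/p$ the space $\Ker F\cap\Ker V$ has basis $F^3e$, and $N_A/\gm N_A$ has basis $e$. Thus $N_A$ and its dual both have $a$-number $r$. The hyperbolic alternating form is a principal quasi-polarization of $G_A$.

Put $\theta=F^2/p$. Applying $p^{-3}F^3$ to (\ref{relation}) gives
$$
e=\sigma^3(\tilde A_1)\theta e+\sigma^3(\tilde A_2)\theta^2e+\theta^3e.
$$
So the lattice in $N_A[1/p]$ spanned by the $\theta^ie$ and $F\theta^ie$, $0\le i\le 2$, is stable under $\theta$, and all slopes are at least $1/2$. Their sum is $\dim N_A/FN_A=3r$. Hence they all equal $1/2$.

(ii) For $M=M_A$ we have $Q=\Hom_W(N_A,W[1/p]/W)$, and $Q[\gm^j]$ consists of the maps that vanish on $\gm^jN_A$. Identify $p^{-1}W/W$ with $k$, and $K$ with $k^r$ by evaluation at $e$. An element $\varphi\in Q[\gm^4]$ gives the point of $\Gamma$ with coordinates
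$$
s_i=\sigma^{3-2i}\varphi(F^iV^{3-i}e),\qquad 0\le i\le 3.
$$
The vector space $\gm^3N_A/\gm^4N_A$ is generated by the entries of the $F^iV^{3-i}e$, subject only to (\ref{relation}). Every linear form on it extends to an element of $Q[\gm^4]$, because $W[1/p]/W$ is an injective $W$-module. This gives (\ref{GammaA}).

(iii) In (\ref{GammaA}) the coordinates $s_1,s_2,s_3$ are free. Substitute $Ts_i$ in the equation of $\Gamma_{A'}$ and compare their coefficients.
\end{proof}

\subsection{The socle pair of a curve}

Let $Y$ be a curve with function field $L$. Put $M=M(Y)$ and $Q=M[1/p]/M$. We use the following standard facts (\cite{Se}, \cite{Il}, Chapter~II). The $D$-module $H=H^1(Y,W\cO)$ is the part of $H^1_{\rm cris}(Y/W)$ of slopes $<1$, so it is the sum of $M$ and of a module on which $F$ is bijective. Moreover $H^1(Y,W_4\cO)=H/V^4H$.

For an $\FF_p$-algebra $R$, the operators
$$
F(w_0,\dots,w_3)=(w_0^p,\dots,w_3^p),\qquad V(w_0,\dots,w_3)=(0,w_0,w_1,w_2)
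$$
on $W_4(R)$ commute, so they act on $\cW(R)=W_4(R)/F^4W_4(R)$. Let $\cW$ be the sheaf $W_4\cO/F^4W_4\cO$ on $Y$. Its stalks $\cW_y=\cW(\cO_y)$ embed into $\cW(L)$, because $\cO_y$ is normal. So $H^0(Y,\cW)$ is their intersection in $\cW(L)$.

\begin{Lm}\label{Lm_sheaf}
{\rm (i)} The $D$-module $H^0(Y,\cW)$ is isomorphic to the submodule of $Q$ killed by $F^4$ and $V^4$. In particular $Q[\gm^4]\simeq H^0(Y,\cW)[\gm^4]$.

{\rm (ii)} The map $\iota(u)=(0,0,0,u^{p^3})$ is a $k$-linear isomorphism $L/L^p\to\cW(L)[\gm]$. It identifies $K=Q[\gm]$ with $H^0(Y,\cO/\cO^p)\subset L/L^p$.
\end{Lm}

\begin{proof}
(i) Consider the exact sequence
$$
0\to W_4\cO\xrightarrow{F^4}W_4\cO\to\cW\to0.
$$
Since $F$ is bijective on $H^0(Y,W_4\cO)=W_4(k)$, the connecting map identifies $H^0(Y,\cW)$ with the kernel of $F^4$ on $H/V^4H$. This is the kernel of $F^4$ on $M/V^4M$. The connecting map is $\sigma^{-4}$-linear and commutes with $F$ and $V$. Compose it with the $\sigma^4$-linear bijection $V^{-4}:M/V^4M\to V^{-4}M/M$.

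(ii) Let $R$ be $L$ or $\cO_y$. A class in $\cW(R)$ is killed by $V$ if and only if $w_0,w_1,w_2$ are $p^4$-th powers. It is then the class of $(0,0,0,w_3)$. This class is killed by $F$ if and only if $w_3\in R^{p^3}$, and is zero if and only if $w_3\in R^{p^4}$. So $\iota$ identifies $R/R^p$ with $\cW(R)[\gm]$. It is additive, and it is linear because $\iota(u)=p^3[u]$, where $[u]$ is the Teichm\"uller lift.
\end{proof}

For $h\in L^{p^4}$, multiplication by $[h]$ preserves $F^4W_4(L)$. It gives a $W$-linear operator on $\cW(L)$, and
\begin{equation}\label{commute}
F[h]=[h^p]F,\qquad V[h^p]=[h]V,\qquad [h]\,\iota(u)=\iota(hu).
\end{equation}

\section{Main statements}

\subsection{Over an algebraically closed field}

\begin{Th}\label{Th_1}
Assume $k$ algebraically closed. For every $r\ge1$ there is a dense open subset $U_r\subset\Mat_r(k)^2$ such that the following holds for $A\in U_r$.

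{\rm (i)} If $Y$ is a curve and $M_A$ is a direct summand of $M(Y)$, then
$$
\gon(Y)\cdot a(Y)\ \ge\ \frac{r^2}{4p^{10}}.
$$

{\rm (ii)} Suppose $r>8p^{10}d$ and put $n=6r$. For every $g\ge n$, the locus in $\cA_g$ where the local-local part is isomorphic to $G_A$ is disjoint from the closure of the locus of Jacobians of curves of gonality at most $d$.
\end{Th}

The locus in (ii) is a union of central leaves. It is non-empty of codimension $n(n+1)/2$ for all $g\ge n$ (\cite{O2,O3}). Taking $M(Y)=G_A$ in (i) gives $\gon(Y)\ge n/(48p^{10})$.

Both this theorem and the next one come from a normal form for $\cP(M(Y))$, valid over any perfect field. Let $a,\rho\ge1$. Choose a nilpotent matrix $J\in\Mat_a(\FF_p)$ in Jordan form, integers $\ell_1\ge\dots\ge\ell_\rho\ge0$ with sum at most $4a$, and vectors $v_1,\dots,v_\rho\in(k^a)^4$. Set
$$
\mathbf J=\diag(J^{p^9},J^{p^7},J^{p^5},J^{p^3}),
$$
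$$
\cP(J,\ell,v)=\bigl(k^a,\ \on{span}\{\mathbf J^jv_\alpha\mid 1\le\alpha\le\rho,\ 0\le j<\ell_\alpha\}\bigr).
$$
There are at most $2^a$ choices of $J$ and at most $2^{4a}$ choices of $\ell$. The parameter $v$ runs through an affine space of dimension $4a\rho$.

\begin{Pp}\label{Pp_normal}
Let $Y$ be a curve over $k$ with $\gon(Y)\le d$ and $a(Y)=a\ge1$. Put $\rho=2p^{10}d$. Then $\cP(M(Y))$ is isomorphic to one of the pairs $\cP(J,\ell,v)$.
\end{Pp}

We prove it in three steps. The first is a special case of Kronecker's classification of pencils.

\begin{Lm}\label{Lm_strings}
Let $E$ be a finite-dimensional subspace of a torsion-free $k[t]$-module. Put $E_i=\{v\in E\mid tv,\dots,t^iv\in E\}$. Then $E$ has a basis of the form
$$
\{t^jv_\alpha\mid 1\le\alpha\le\dim E/E_1,\ 0\le j<\ell_\alpha\}
$$
such that each $E_i$ is spanned by the $t^jv_\alpha$ with $i+j<\ell_\alpha$.
\end{Lm}

\begin{proof}
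The intersection of the $E_i$ is finite-dimensional and stable under $t$, so it is zero. For $i\ge1$, multiplication by $t$ induces an injection $E_i/E_{i+1}\to E_{i-1}/E_i$. Choose representatives of bases of these quotients by descending induction on $i$: at each step multiply the previous representatives by $t$ and complete them to a basis.
\end{proof}

Fix a non-constant $x\in L$ of degree at most $d$. Write $(K,\Gamma)=\cP(M(Y))$, with $K\subset L/L^p$ as in Lemma~\ref{Lm_sheaf}. Let $t$ be multiplication by $x^p$ on $L/L^p$. Since $L/L^p$ is a vector space over $L^p$, it is a torsion-free $k[t]$-module.

\begin{Lm}\label{Lm_J}
There is a nilpotent endomorphism $J$ of $K$ such that $t^mu=J^mu$ whenever $m\ge 0$ and both $u$ and $t^mu$ lie in $K$.
\end{Lm}

\begin{proof}
Apply Lemma~\ref{Lm_strings} to $E=K$. Let $J$ send each basis vector $t^jv_\alpha$ to the next one in its string, and the last one to $0$. Then $J^m=t^m$ on $E_m$. Suppose that $u$ and $t^mu$ lie in $K$, and let $0\le i\le m$. The section $t^iu$ of $\cO/\cO^p$ is regular away from the poles of $x$. It is regular at these poles too, since it equals $x^{-p(m-i)}t^mu$. So $u\in E_m$.
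\end{proof}

Let $\tau=\diag(t^{p^9},t^{p^7},t^{p^5},t^{p^3})$. This operator on $(L/L^p)^4$ is linear for (\ref{twist}). A non-zero polynomial in $\tau$ multiplies each coordinate by a non-zero element of $L^p$, so $(L/L^p)^4$ is a torsion-free $k[\tau]$-module.

\begin{Lm}\label{Lm_defect}
The subspace $\{v\in\Gamma\mid\tau v\in\Gamma\}$ has codimension at most $2p^{10}d$ in $\Gamma$.
\end{Lm}

\begin{proof}
Put $h=x^{p^7}$. By (\ref{commute}), for $j\le3$ we have on $\cW(L)$
\begin{equation}\label{commute2}
F^iV^j[h]=[x^{p^{7+i-j}}]\,F^iV^j.
\end{equation}
Also $V^4=0$. So $[h]$ preserves $\cW(L)[\gm^4]$.

View $Q[\gm^4]$ inside $H^0(Y,\cW)$ by Lemma~\ref{Lm_sheaf}, and put
$$
Q'=\{w\in Q[\gm^4]\mid [h]w\in H^0(Y,\cW)\}.
$$
If $w\in Q'$ has image $v\in\Gamma$, then $[h]w$ lies in $Q[\gm^4]$. Its image in $\Gamma$ is $\tau v$, by (\ref{commute2}) with $i+j=3$. It is therefore enough to bound the length of the $W$-module $Q[\gm^4]/Q'$.

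The section $[h]w$ is always regular away from the poles of $x$. So $Q[\gm^4]/Q'$ embeds into the sum, over the poles $y$ of $x$, of the modules $\cW_y/[h^{-1}]\cW_y$. Each of these is a quotient of $W_4(\cO_y)/[h^{-1}]$, which has a filtration with graded pieces $\cO_y/(h^{-p^i})$, $0\le i\le3$. Hence the length is at most
$$
(1+p+p^2+p^3)\deg h\ \le\ 2p^{10}d. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pp_normal}]
By Lemmas~\ref{Lm_strings} and~\ref{Lm_defect}, $\Gamma$ has a basis made of at most $\rho$ strings $v_\alpha,\tau v_\alpha,\dots,\tau^{\ell_\alpha-1}v_\alpha$. All these vectors lie in $K^4$, so $\tau^jv_\alpha=\mathbf J^jv_\alpha$ for $j<\ell_\alpha$, with $J$ as in Lemma~\ref{Lm_J}. Identify $K$ with $k^a$ by a Jordan basis of $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th_1}]
Fix $a,d\ge1$, put $\rho=2p^{10}d$, and fix $J$ and $\ell$. Let $Z$ be the set of $(v,A)$ such that $\cP_A$ is a direct summand of $\cP(J,\ell,v)$. This condition says that there exist two matrices, with product the identity of $k^r$, which are morphisms of pairs in the two directions. It is expressed by the solvability of polynomial equations in the variables and their $p^3$-th roots. So $Z$ is constructible, by Chevalley's theorem.

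By Lemma~\ref{Lm_MA}(iii), an isomorphism $\cP_A\to\cP_{A'}$ lies in the finite group $\GL_r(\FF_{p^6})$, and together with $A$ it determines $A'$. With Remark~\ref{KS}, this shows that the projection $(v,A)\mapsto v$ has finite fibres on $Z$. So the image of $Z$ in $\Mat_r(k)^2$ has dimension at most $4a\rho=8p^{10}ad$. This is less than $2r^2$ when $ad<r^2/(4p^{10})$. Remove from $\Mat_r(k)^2$ the closures of these images, for the finitely many $(a,d,J,\ell)$ satisfying this inequality.

For each non-scalar $T\in\Mat_r(\FF_{p^6})$, remove also the proper linear subspace where $\sigma^3(T)A_1=A_1\sigma^{-1}(T)$. Let $U_r$ be the remaining open set. For $A\in U_r$ the pair $\cP_A$ is indecomposable. By Proposition~\ref{Pp_normal},
\begin{equation}\label{key}
\cP_A \text{ is a direct summand of }\cP(M(Y))\ \Longrightarrow\ \gon(Y)\,a(Y)\ge r^2/(4p^{10}).
\end{equation}
Part (i) now follows from Lemma~\ref{Lm_MA}(ii).

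A point of the closure in (ii) is the Jacobian of a stable curve of compact type which is a specialization of a smooth curve of gonality at most $d$. Its components $Y_i$ have gonality at most $d$. Indeed, $Y_i$ defines a valuation of the function field of the geometric generic fibre. Its restriction to a rational subfield of index at most $d$ has a rational residue field, of index at most $d$ in $k(Y_i)$.

Suppose that $\bigoplus M(Y_i)\simeq G_A$. By Remark~\ref{KS}, the indecomposable pair $\cP_A$ is a direct summand of some $\cP(M(Y_i))$. But $\gon(Y_i)\,a(Y_i)\le 2rd<r^2/(4p^{10})$, which contradicts (\ref{key}).
\end{proof}

\subsection{Over a finite field}

Let $k=\FF_q$. We recall the model of \cite{CEZ}. Give $W^{2g}$ the standard symplectic form, and put $\Delta=\diag(1_g,p1_g)$ and $\Delta'=\diag(p1_g,1_g)$. The structures of principally quasi-polarized Dieudonn\'e module on $W^{2g}$ are given by
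$$
F=u\Delta v\circ\sigma,\qquad V=\sigma^{-1}\circ v^{-1}\Delta'u^{-1},\qquad u,v\in\Sp_{2g}(W).
$$
A random module of dimension $g$ is obtained by choosing $u$ and $v$ independently for the Haar measure.

\begin{Th}\label{Th_2}
Let $d\ge1$ and $r\ge17p^{10}d$. There is $A\in\Mat_r(\FF_q)^2$ with the following properties.

{\rm (i)} No curve $Y$ over $\FF_q$ with $\gon(Y)\le d$ satisfies $M(Y)/p^2\simeq G_A/p^2$.

{\rm (ii)} There is $c>0$ such that, for all $g\ge 6r$, the local-local part $M$ of a random module of dimension $g$ satisfies $M/p^2\simeq G_A/p^2$ with probability at least $c$.

In particular, as $g\to\infty$, the $p$-divisible groups of hyperelliptic Jacobians over $\FF_q$ do not follow the distribution of \cite{CEZ}.
\end{Th}

\begin{proof}
(i) If such a curve exists, then $a(Y)=2r$. By Proposition~\ref{Pp_normal}, $\cP_A$ is then a direct summand of a pair $\cP(J,\ell,v)$ with $a=2r$ and $\rho=2p^{10}d$. There are at most $2^{5a}q^{4a\rho}$ such pairs, and each has at most $2^a$ direct summands up to isomorphism. By Lemma~\ref{Lm_MA}(iii), each isomorphism class contains at most $q^{r^2}$ of the pairs $\cP_A$. So the number of $A$ for which (i) fails is at most
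$$
2^{12r}\,q^{16p^{10}dr}\,q^{r^2}\ <\ q^{2r^2}.
$$

(ii) This holds for every $A$. Put $n=6r$, $W_2=W/p^2$ and $S_g=|\Sp_{2g}(W_2)|$. The reduction of $(F,V)$ modulo $p^2$ is uniformly distributed on a finite set $\Omega_g$, which is one orbit of $\Sp_{2g}(W_2)^2$. We first bound $|\Omega_g|$. Consider matrices over $W_2$ of the form
$$
u=\begin{pmatrix}\alpha&\beta\\ p\gamma&\delta\end{pmatrix},\qquad
v^{-1}=\begin{pmatrix}\alpha&p\beta\\ \gamma&\delta\end{pmatrix},
$$
where ${}^t\alpha\gamma$ and ${}^t\beta\delta$ are symmetric and ${}^t\alpha\delta-p\,{}^t\gamma\beta=1$. Both are symplectic, and they satisfy $u\Delta v=\Delta$ and $v^{-1}\Delta'u^{-1}=\Delta'$. One may choose freely $\alpha\in\GL_g(W_2)$ and the two symmetric matrices; the last equation then determines $\delta$. So the stabilizer of a point of $\Omega_g$ has at least $|\GL_g(W_2)|\,q^{2g(g+1)}$ elements. The usual formulas for the orders of $\GL_g$ and $\Sp_{2g}$ give
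$$
|\Omega_g|\ \le\ S_g\prod_{i=1}^g(1+q^{-i}).
$$

Next we produce points of $\Omega_g$. There are $S_g/S_{g-n}$ symplectic embeddings of $G_A/p^2$ into $W_2^{2g}$. An ordinary structure on the orthogonal complement is given by an ordered pair of complementary lagrangians and a $\sigma$-linear bijection $F$ of the first one. There are $S_{g-n}$ such structures. All these data lift to $W$, so they define points of $\Omega_g$. The Fitting decompositions of $F$ and $V$ recover the image of the embedding and the ordinary structure, so each point is obtained at most $S_n$ times. We may therefore take
$$
c=S_n^{-1}\prod_{i\ge1}(1+q^{-i})^{-1}. \qedhere
$$
\end{proof}

\subsection{Ekedahl--Oort types in characteristic three}

Assume now that $k$ is algebraically closed and $p=3$. The Dieudonn\'e module of the $p$-torsion of the Jacobian of $Y$ is $H^1_{\rm dR}(Y)$ (\cite{Od}), and it is polarized by the cup product. A self-dual $BT_1$ module has a polarization, which is unique up to isomorphism, and it defines a non-empty Ekedahl--Oort stratum (\cite{O1}; see also \cite{PU}, Section~2).

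Let $E$ be the $BT_1$ module with basis $e_0,\dots,e_4,f_0,\dots,f_4$ and
$$
Fe_i=e_{i+2},\qquad Ve_i=e_{i+3},\qquad Ff_i=f_{i+3},\qquad Vf_i=f_{i+2},
$$
where vectors with index greater than $4$ are zero. It is polarized by the alternating form whose only non-zero values on basis vectors are $\s{e_i,f_{4-i}}=-\s{f_{4-i},e_i}=1$. Let $I$ be the quotient of $D/p$ by the left ideal generated by $F^2+V^2$. Let $O$ be the $BT_1$ module of an ordinary elliptic curve.

\begin{Th}\label{Th_3}
For $g\ge21$ there is no hyperelliptic curve $Y$ of genus $g$ in characteristic $3$ with
\begin{equation}\label{type}
H^1_{\rm dR}(Y)\simeq E\oplus I^{8}\oplus O^{g-21}.
\end{equation}
\end{Th}

The codimension of the stratum (\ref{type}) does not depend on $g$, so it is at most $\dim\cA_{21}=231$.

We compare two descriptions of a sesquilinear form. In a polarized $BT_1$ module put $K=\Ker F\cap\Ker V$. For $s,s'\in K$ choose $z$ with $Fz=s'$ and set
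$$
b(s,s')=\s{s,z}.
$$
This does not depend on $z$, because $\Ker F$ is isotropic.

For any sesquilinear form $b$ on a space $K$, let $\Lambda$ and $\Lambda'$ be its left and right kernels, and put $\nu(b)=\dim\Lambda/(\Lambda\cap\Lambda')$. Put $\Lambda_0=K$ and $\Lambda_{i+1}=\{s\mid b(s,\Lambda_i)=0\}$. These constructions are compatible with orthogonal sums.

\begin{Lm}\label{Lm_form1}
For the module in (\ref{type}) one has $\dim K=12$, $\dim\Lambda=9$ and $\nu(b)=1$. The form $b$ is not an orthogonal sum of two non-zero forms.
\end{Lm}

\begin{proof}
The factor $I^8$ contributes to $K$ a space $R$ of dimension $8$. It lies in both kernels, because $R\subset F^2(I^8)$ and the image of $F$ is isotropic. The factor $E$ contributes $e_3,e_4,f_3,f_4$. On these vectors the non-zero values of $b$ are $b(e_4,f_3)$, $b(f_3,e_3)$ and $b(e_3,f_4)$. So $\Lambda=R+kf_4$, $\Lambda'=R+ke_4$, and
$$
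\Lambda_2=R+ke_4+kf_3+kf_4,\qquad \Lambda_3=\Lambda_4=R+kf_3+kf_4.
$$
If $b$ were a sum of two non-zero forms, one of them would have $\nu=0$, and so equal left and right kernels. For that summand $\Lambda_3$ is the kernel and $\Lambda_4$ is the whole space. This contradicts $\Lambda_3=\Lambda_4$.
\end{proof}

Write $\mathsf S_j=H^0(\PP^1,\cO(j))$, and $\Fr$ for the absolute Frobenius.

\begin{Lm}\label{Lm_form2}
Let $Y$ be hyperelliptic with $a(Y)=12$. There are a $\sigma$-linear bijection $\mathsf S_{11}\to K$ and a linear form $m$ on $\mathsf S_{44}$ such that $b$ becomes $(U,U')\mapsto m(U^3U')$.
\end{Lm}

\begin{proof}
Let $\pi:Y\to\PP^1$ be the double cover. Let $B=\Fr_*\cO/\cO\subset\Fr_*\Omega^1$ be the sheaf of locally exact differentials on $Y$, so that $K=H^0(Y,B)$. The invariant part of $\pi_*B$ is the analogous sheaf on $\PP^1$, which has no cohomology. The anti-invariant part is a vector bundle of rank $2$ with $\chi=0$ and $h^0=12$, so it is $\cO(11)\oplus\cO(-13)$. Hence there is
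$$
\eta\in H^0(Y,B\otimes\pi^*\cO(-11))\subset H^0(Y,\Omega^1\otimes\pi^*\cO(-33))
$$
such that $U\mapsto U^3\eta$ is a bijection $\mathsf S_{11}\to K$.

If $s'\in K$ and $Fz=s'$, then the image of $z$ in $H^1(Y,\cO)$ is, up to a fixed sign, the image of $s'$ under the connecting map of $0\to\cO\to\Fr_*\cO\to B\to0$. Twist this sequence by $\pi^*\cO(-11)$, and let $\xi\in H^1(Y,\pi^*\cO(-11))$ be the image of $\eta$. The image of $U'^3\eta$ in $H^1(Y,\cO)$ is then $U'\xi$. So we may take $m(T)=\pm\s{T\eta,\xi}$, where the bracket is Serre duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th_3}]
Suppose that $Y$ exists, and view $b$ as a form on $\mathsf S_{11}$ by Lemma~\ref{Lm_form2}. We first show that $\Lambda=P\cdot \mathsf S_8$ for some non-zero $P\in\mathsf S_3$. By Serre duality and adjunction,
$$
m\in \Ext^1(\cO(33),\cO(-13))=\Ext^1(\cO(11),\Fr_*\cO(-13)).
$$
Since $\Fr_*\cO(-13)\simeq\cO(-5)^3$, we get an extension
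$$
0\to\cO(-5)^3\to\cG\to\cO(11)\to0
$$
with connecting map $U\mapsto m(U^3\,\cdot\,)$. So $H^0(\PP^1,\cG)=\Lambda$, of dimension $9$.

Let $\cG^+$ be the sum of the line bundles of non-negative degree in a splitting of $\cG$, and let $j$ be its rank. Its degree is $9-j$. The map $\cG^+\to\cO(11)$ is non-zero, so its kernel has rank $j-1$ and degree at least $-2-j$. This kernel is a subsheaf of $\cO(-5)^3$, whence $-2-j\le-5(j-1)$. Thus $j=1$ and $\cG^+\simeq\cO(8)$, which gives $\Lambda=P\cdot\mathsf S_8$.

The products $U^3U'$ with $U\in\mathsf S_8$ and $U'\in\mathsf S_{11}$ span $\mathsf S_{35}$. So $m$ vanishes on $P^3\mathsf S_{35}$, and it factors through restriction to the divisor of $P^3$. This divisor has degree $9$, so $\mathsf S_{11}$ restricts surjectively to it. It follows that $b$ is the orthogonal sum of a zero form and of one form $b_y$ for each zero $y$ of $P$. If $y$ has multiplicity $\mu$ and $t$ is a local coordinate at $y$, then
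$$
b_y(U,U')=m_y(U^3U')\quad\text{on }k[t]/(t^{3\mu})
$$
for some linear form $m_y$. Since $\Lambda=P\cdot\mathsf S_8$, the left kernel of $b_y$ is exactly $(t^\mu)$. In particular $b_y\ne0$.

By Lemma~\ref{Lm_form1}, $P$ has a single zero, so $\mu=3$. Let $\kappa\le 8$ be the largest integer with $m_y(t^\kappa)\ne0$. We have $\kappa\ge6$, because $t^2$ is not in the left kernel. The linear forms $b_y(1,\cdot)$ and $b_y(t,\cdot)$ are then independent on the left kernel $(t^3)$, as one sees by evaluating them at $t^\kappa$ and $t^{\kappa-3}$. Both vanish on the right kernel. Hence $\nu(b)\ge2$, which contradicts Lemma~\ref{Lm_form1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CEZ} B.~Cais, J.~Ellenberg, D.~Zureick-Brown, Random Dieudonn\'e modules, random $p$-divisible groups, and random curves over finite fields, J. Inst. Math. Jussieu 12 (2013), 651--676.

\bibitem{Ek} T.~Ekedahl, On supersingular curves and abelian varieties, Math. Scand. 60 (1987), 151--178.

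\bibitem{El} A.~Elkin, The rank of the Cartier operator on cyclic covers of the projective line, J. Algebra 327 (2011), 1--12.

\bibitem{EP} A.~Elkin, R.~Pries, Ekedahl--Oort strata of hyperelliptic curves in characteristic 2, Algebra Number Theory 7 (2013), 507--532.

\bibitem{GTW} D.~Garton, J.~Thunder, C.~Weir, The distribution of $a$-numbers of hyperelliptic curves in characteristic three, preprint (2024).

\bibitem{GP} D.~Glass, R.~Pries, Hyperelliptic curves with prescribed $p$-torsion, Manuscripta Math. 117 (2005), 299--317.

\bibitem{Il} L.~Illusie, Complexe de de Rham--Witt et cohomologie cristalline, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 501--661.

\bibitem{KKM} T.~Kailath, S.-Y.~Kung, M.~Morf, Displacement ranks of matrices and linear equations, J. Math. Anal. Appl. 68 (1979), 395--407.

\bibitem{Od} T.~Oda, The first de Rham cohomology group and Dieudonn\'e modules, Ann. Sci. \'Ecole Norm. Sup. 2 (1969), 63--135.

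\bibitem{O1} F.~Oort, A stratification of a moduli space of abelian varieties, in: Moduli of abelian varieties (Texel Island, 1999), Birkh\"auser, 2001, 345--416.

\bibitem{O2} F.~Oort, Foliations in moduli spaces of abelian varieties, J. Amer. Math. Soc. 17 (2004), 267--296.

\bibitem{O3} F.~Oort, Foliations in moduli spaces of abelian varieties and dimension of leaves, in: Algebra, arithmetic, and geometry, Vol.~II, Birkh\"auser, 2009, 465--501.

\bibitem{P1} R.~Pries, Current results on Newton polygons of curves, arXiv:1806.04654.

\bibitem{P2} R.~Pries, The Torelli locus and Newton polygons, arXiv:2509.00998.

\bibitem{PU} R.~Pries, D.~Ulmer, Every $BT_1$ group scheme appears in a Jacobian, arXiv:2101.07946.

\bibitem{Re} R.~Re, The rank of the Cartier operator and linear systems on curves, J. Algebra 236 (2001), 80--92.

\bibitem{Se} J.-P.~Serre, Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$, in: Symposium internacional de topolog\'{\i}a algebraica, Mexico, 1958, 24--53.

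\end{thebibliography}

\end{document}
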